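\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,left=25mm,top=33mm,right=25mm,bottom=33mm]{geometry}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Non-concentration for eigenfunctions of polygons]{Planck-scale non-concentration for eigenfunctions of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every polygon, almost all Laplace eigenfunctions have $L^4$ norm at most a power of the logarithm of the eigenvalue. Up to this logarithm, this is the size predicted by the Random Wave Model. We also obtain a power saving for their sup-norm and, in rational polygons, an essentially optimal bound for their $L^6$ norm. The proof replaces the plane waves of the torus by beams which follow billiard trajectories for a polynomially long time. It rests on an estimate for the self-intersections of such beams, valid with no assumption on the angles or on the dynamics.
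\end{abstract}
\maketitle

\section{Introduction}

\subsection{Laplace eigenfunctions on polygons}
By a \emph{polygon} we mean a bounded connected open set $P\subset\mathbb R^2$ whose boundary consists of finitely many disjoint simple closed polygonal curves. Let $\{f_j\}$ be any real orthonormal basis of $L^2(P)$ such that
\[
\Delta f_j+\lambda_j^2f_j=0,\qquad \lambda_1\le\lambda_2\le\dots,
\]
with Dirichlet, or with Neumann, boundary conditions. Weyl's law gives $\lambda_j^2\asymp j$ for large $j$. We are interested in how evenly $f_j$ spreads over $P$, down to the Planck scale $1/\lambda_j$, and we measure this through $L^p$ norms. The general bounds are
\begin{equation}\label{Sogge}
\|f_j\|_4\ll\lambda_j^{1/8},\qquad \|f_j\|_6\ll\lambda_j^{1/6},\qquad \|f_j\|_\infty\ll\lambda_j^{1/2},
\end{equation}
see Sogge \cite{So} for closed surfaces and Blair, Ford and Marzuola \cite{BFM} for polygons. They are compatible with all the mass of $f_j$ lying on a set of area $\lambda_j^{-1/2}$.

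\subsection{The Random Wave Model}
Berry \cite{Be} proposed that a typical eigenfunction of an ergodic billiard behaves, at Planck scale, like a Gaussian field. Its moments should then remain bounded. The weaker statement
\begin{equation}\label{RWM}
\|f_j\|_p\ll_\epsilon\lambda_j^{\epsilon}
\end{equation}
is already a central conjecture, see \cite{IS} for hyperbolic surfaces.

On the square torus, Bourgain \cite{Bo} and Buckley and Wigman \cite{BW} computed all the moments of ``generic'' eigenfunctions and deduced the asymptotic number of nodal domains. Sartori \cite{Sa}, whose work is our starting point, did the same in balls slightly larger than the Planck scale. These results come from counting additive relations between lattice points on circles. The first case, relations of length four, is Zygmund's bound $\|f\|_4\ll1$ \cite{Zy}. A general polygon is also flat, but it has no lattice and its eigenfunctions are not explicit. We prove that, for almost all eigenfunctions, Zygmund's bound survives up to logarithms.

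\subsection{Statement of main results}

\begin{thm}\label{main}
There is an absolute constant $C$ such that, for every polygon $P$ and all $N\ge2$,
\[
\frac1N\sum_{j\le N}\|f_j\|_4^2\ll_P(\log N)^C,\qquad
\frac1N\sum_{j\le N}\|f_j\|_\infty^2\ll_P N^{\frac12-\frac1{102}}(\log N)^C.
\]
\end{thm}

The billiard flow is ergodic in a generic polygon \cite{KMS} and, by a recent preprint \cite{OAI}, in every triangle with an angle which is an irrational multiple of $\pi$. So Theorem \ref{main} gives \eqref{RWM}, for $p\le4$ and almost all $j$, in a large class of ergodic billiards. We can go further when $P$ is \emph{rational}, that is, when the angle between any two of its sides lies in $\pi\mathbb Q$.

\begin{thm}\label{rational}
Let $P$ be a rational polygon and let $\epsilon>0$. Then
\[
\frac1N\sum_{j\le N}\|f_j\|_6^2\ll_{P,\epsilon}N^{\epsilon},\qquad
\frac1N\sum_{j\le N}\|f_j\|_\infty^2\ll_P N^{1/3}(\log N)^C.
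\]
\end{thm}

For individual eigenfunctions we obtain the following.

\begin{cor}\label{cor}
For every polygon there is a set of indices $j$ of density one along which, with a larger absolute constant $C$, the following hold.
\begin{enumerate}
\item $\|f_j\|_4\ll(\log\lambda_j)^C$, $\ \|f_j\|_1\gg(\log\lambda_j)^{-C}$ and $\|f_j\|_\infty\ll\lambda_j^{1/2-1/103}$.
\item $\int_Af_j^2\ll|A|^{1/2}(\log\lambda_j)^C$ for every measurable $A\subset P$. In particular, at least $\lambda_j^2(\log\lambda_j)^{-O(1)}$ balls of radius $1/\lambda_j$ are needed to cover half of the mass of $f_j$.
\item $\sum_{\mathcal D}\sup_{\mathcal D}|f_j|^4\ll\lambda_j^2(\log\lambda_j)^C$, where $\mathcal D$ runs over the nodal domains of $f_j$.
\end{enumerate}
If $P$ is rational, we may also require $\|f_j\|_6\le\lambda_j^{o(1)}$ and $\|f_j\|_\infty\le\lambda_j^{1/3+o(1)}$.
\end{cor}

\begin{rem}
These results fall short of the full Random Wave Model. We do not prove that $f_j$ is asymptotically Gaussian, we do not obtain the asymptotic number of its nodal domains, and we do not know whether the logarithms can be removed. An exceptional set of indices should be expected, in view of the ``superscars'' predicted by Bogomolny and Schmit \cite{BS}.
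\end{rem}

\subsection{Self-intersections of long beams}\label{beams}
Gluing two copies of $P$ along the boundary gives a closed oriented surface $M$, which is flat outside a finite non-empty set $\Sigma$ of cone points. We work on an arbitrary connected surface of this kind. Let $\mathcal X$ be the unit tangent bundle of $M\setminus\Sigma$, with points $z=(x,\theta)$ and measure $dz=dx\,d\theta$, where $d\theta$ has total mass one.

We say that $z$ is \emph{$(\ell,w)$-free} if there is an orientation preserving local isometry
\[
D_z:(-\ell,\ell)\times(-w,w)\to M\setminus\Sigma
\]
whose differential at the origin sends $(1,0)$ to $z$. In the polygon, this says that the beam of half-length $\ell$ and half-width $w$ around the trajectory of $z$ meets no vertex. Let $\mu_z$ be the density of the image under $D_z$ of the uniform probability measure on the rectangle. Thus $4\ell w\,\mu_z(x)$ counts the passages of the beam over $x$. Our geometric input is the following.

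\begin{prop}\label{classical}
Let $w$ be sufficiently small in terms of $M$, let $w\le\ell\le1/w$, and let $Z\subset\mathcal X$ be a measurable set of $(300\ell,300w)$-free vectors.
\begin{enumerate}
\item We have $\int_Z\|\mu_z\|_2\,dz\ll\log^2(1/w)+\big(|Z|/(\ell w)\big)^{1/2}$.
\item If $\ell\ge w^{-1/2}$, then $\int_Z\|\mu_z\|_\infty\,dz\ll w^{-16/17}$.
\item If $M$ is a translation surface, then $\int_Z\|\mu_z\|_\infty\,dz\ll\log(1/w)+|Z|/(\ell w)$.
\end{enumerate}
\end{prop}

\subsection{Correlations without lattice points}
We briefly describe how Proposition \ref{classical} is used. The part of an eigenfunction of frequency $\lambda$ which travels in an arc of directions of length $1/n$ has essentially constant modulus on rectangles of size
\[
\ell=n^2/\lambda,\qquad w=n/\lambda.
\]
Such a rectangle meets a vertex with probability $O(\ell w)$. We can therefore refine the directions until $n\approx\lambda^{2/3}$ and $\ell\approx\lambda^{1/3}$, setting aside at each step the rectangles which meet a vertex. At the last step $\ell w\approx1$, so a single beam has about the same area as $P$. By Proposition \ref{classical} it is also well spread over $P$, and it can play the role that a plane wave plays on the torus.

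As in Zygmund's argument, four beams interact only if their directions cancel in pairs. This bounds $\|f_j\|_4^2$ by an expression which is \emph{linear} in the masses that $f_j$ gives to the beams. Such an expression can be averaged over $j$ by Bessel's inequality. In particular, we never have to describe the diffraction at a vertex.

\subsection{Related results}
The closest earlier result we know is due to Sogge and Zelditch \cite{SZ}. On a closed surface whose closed geodesics have measure zero, they proved $\|f_j\|_4=o(\lambda_j^{1/8})$ for almost all $j$. In non-positive curvature the estimates \eqref{Sogge} have been improved by powers of $\log\lambda_j$, see \cite{BlS} and the references therein. Bounds of the strength of \eqref{RWM} are known in arithmetic settings, see the recent preprints \cite{T2} for the square torus and \cite{HM} for Hecke--Maass forms. Chabert and Lefeuvre \cite{CL} obtained a power saving in the sup-norm for another system of zero entropy, the magnetic Laplacian at the critical energy.

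For polygons, equidistribution of almost all eigenfunctions at fixed scales is due to Zelditch and Zworski \cite{ZZ} in the ergodic case, and to Marklof and Rudnick \cite{MR} in the rational case, see also \cite{HiM}.

We borrow several ideas. Waves travelling along vertex-free channels appear in \cite{BS}. Lemma \ref{GK} is a velocity averaging estimate in the spirit of \cite{GLPS}, and we prove it with the Fourier mode identity of Guillemin and Kazhdan \cite{GK}, compare also \cite{Fo}. Lemma \ref{square} adapts the square function estimate of Fefferman and C\'ordoba \cite{Fe,Co}. Theorem \ref{rational} uses Masur's counting theorem \cite{Ma} and the decoupling theorem of Bourgain and Demeter \cite{BD}.

\subsection{Notation}
We write $A\ll B$ or $A=O(B)$ if $|A|$ is at most a constant times $B$, and $A\asymp B$ if $A\ll B\ll A$. Implied constants may depend on $M$, and on $\epsilon$ when it is present. The letter $C$ denotes an absolute constant which may change from line to line. We write $|A|$ for the measure of a set $A$, and we rescale $M$ to have diameter one.

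\section{Preliminaries}

\subsection{Flat surfaces background}
Let $g_t$ be the geodesic flow on $\mathcal X$, which is defined for all times almost everywhere, and let $R_\alpha$ be the rotation of the fibres by the angle $\alpha$. Both preserve $dz$. In flat coordinates put
\[
X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .
\]
These vector fields are globally defined on $\mathcal X$. They commute, they preserve $dz$, and $X^2+Y^2=\Delta$ on functions of $x$.

For $v=(s,y)\in\mathbb R^2$ we write $z+v$ for the image of $z$ under the time one flow of $sX+yY$, when this exists. The map $z\mapsto z+v$ is injective and measure preserving on its domain. Inside a free rectangle, $D_z(v)$ is the base point of $z+v$.

\begin{lem}\label{geom}
\begin{enumerate}
\item For $0<w\le\ell$, the vectors which are not $(\ell,w)$-free have measure $O(\ell w)$.
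\item A local isometry from a convex planar set of diameter at most $10$ to $M\setminus\Sigma$ is at most $O(1)$ to one.
\item There is $c=c(M)>0$ such that the Euclidean disc of radius $c\dist(x,\Sigma)$ around any point $x$ is embedded.
\end{enumerate}
\end{lem}

\begin{proof}
If $z=(x,\theta)$ is not free, the exponential map at $x$ is not defined on the whole rectangle. So a segment of length $t\le2\ell$, whose vector lies in the rectangle, joins $x$ to $\Sigma$. Given this segment, $\theta$ lies in a set of measure $O(\min(1,w/t))$. Using polar coordinates based at the cone points, the measure in (1) is $\ll\int_0^{2\ell}\min(1,w/t)\,t\,dt\ll\ell w$.

For (2), cut the set into $O(1)$ convex pieces, each mapped into a flat disc or into a conical neighbourhood of a point of $\Sigma$. A convex set which misses the tip of a cone of angle $\alpha$ subtends an angle at most $\pi$ there. Hence it covers each point at most $1+\pi/\alpha$ times. Part (3) holds on each cone by scaling, and elsewhere by compactness.
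\end{proof}

\subsection{Spectral background}
From now on $\{f_j\}$ is a real orthonormal eigenbasis for the Friedrichs Laplacian of $M$. Since $M$ is bi-Lipschitz to a smooth surface, the heat kernel bound of Nash and the mean value inequality of Moser hold on $M$, see \cite{SC}. The first gives, uniformly in $x\in M$ and $T\ge1$,
\begin{equation}\label{Weyl}
\sum_{\lambda_j\le T}f_j(x)^2\ll T^2,\qquad\text{and hence}\qquad\#\{j:\lambda_j\le T\}\ll T^2 .
\end{equation}
The second says that, if $u\in H^1(M)$ is non-negative and $\Delta u+T^2u\ge0$ weakly, then
\begin{equation}\label{Moser}
u(x)^p\ll T^2\int_{B(x,1/T)}u^p\qquad(p=2,4).
\end{equation}

\subsection{An averaging lemma}

\begin{lem}\label{GK}
Let $u$ be a measurable function on $\mathcal X$, supported over a compact subset of $M\setminus\Sigma$, with bounded derivatives up to order two along $X$ and $Y$. Then
\[
\Big\|\int Yu\,d\theta\Big\|_{L^2(M)}^2\le4\|Xu\|_2\|Yu\|_2 .
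\]
\end{lem}

\begin{proof}
Write $u=\sum_mu_m$, where $u_m\circ R_\alpha=e^{im\alpha}u_m$. The operator $\eta=X+iY$ lowers $m$ by one and $\bar\eta=X-iY$ raises it by one. As $X$ and $Y$ are skew-symmetric and commute, we have $\|\eta u_m\|_2=\|\bar\eta u_m\|_2=:e_m$. Therefore
\[
|e_{m-1}^2-e_{m+1}^2|=\big|\|(\bar\eta u)_m\|_2^2-\|(\eta u)_m\|_2^2\big|\le4\|(Xu)_m\|_2\|(Yu)_m\|_2 .
\]
Since $e_m\to0$ as $|m|\to\infty$, summing over $m\ge1$ and over $m\le-1$ gives $e_{\pm1}^2\le4\|Xu\|_2\|Yu\|_2$. It remains to observe that $(Yu)_0=(\eta u_1-\bar\eta u_{-1})/2i$.
\end{proof}

\section{Self-intersections of long beams}

In this section we prove Proposition \ref{classical}. We begin with beams whose cross-sections have mean zero.

\subsection{Oscillating packets}
Let $0<r\le\min(\tau,1)$ and let $z$ be $(2\tau,2r)$-free. A \emph{$(\tau,r)$-packet at $z$} is a function on $M$ of the form
\[
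p(x)=\frac1{\tau r}\sum_{D_z(s,y)=x}(\partial_2Q)\Big(\frac s\tau,\frac yr\Big),
\]
where $Q$ is smooth, is supported in $[-1,1]^2$, and has $C^4$ norm at most one. Let $m_{\tau,r}(z)$ be the supremum of $\|p\|_2$ over these packets, and put $m_{\tau,r}(z)=0$ if $z$ is not free. The next lemma says that, in mean square, a packet is no larger than it would be if its rectangle were embedded.

\begin{lem}\label{packet}
We have $\int_{\mathcal X}m_{\tau,r}(z)^2\,dz\ll(\tau r)^{-1}$.
\end{lem}

\begin{proof}
Choose measurably, from a countable dense family, profiles $Q_z$ whose packets satisfy $\|p_z\|_2\ge m_{\tau,r}(z)/2$. Given a bounded function $c$ supported on the $(2\tau,2r)$-free vectors, define
\[
u(z')=\frac1\tau\int c(z'-v)\,Q_{z'-v}\Big(\frac s\tau,\frac yr\Big)dv,\qquad v=(s,y),
\]
where the integrand is zero if $z'-v$ does not exist. Whenever $z=z'-v$ contributes, a neighbourhood of $v$ of radius $r$ lies in the free rectangle of $z$. Hence $u$ vanishes near $\Sigma$, and its derivatives along $X$ and $Y$ can be moved onto the arguments $s$ and $y$ of $Q$. As $z\mapsto z+v$ preserves the measure, we obtain
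\[
\int Yu\,d\theta=\int c(z)p_z\,dz,\qquad\|Yu\|_2\ll\|c\|_2,\qquad\|Xu\|_2\ll\frac r\tau\|c\|_2 .
\]
Lemma \ref{GK} and duality now give
\begin{equation}\label{bessel}
\int|\langle p_z,h\rangle|^2dz\ll\frac r\tau\|h\|_2^2\qquad\text{for all }h\in L^2(M).
\end{equation}

The function $r^2\Delta p_z$ has the same form as $p_z$, with profile $(r/\tau)^2\partial_1^2Q_z+\partial_2^2Q_z$. This profile is bounded in $C^2$, so \eqref{bessel} holds for $r^2\Delta p_z$ as well. Since $p_z$ is smooth and vanishes near $\Sigma$, taking $h=f_j$ yields
\[
\int|\langle p_z,f_j\rangle|^2dz\ll\frac r\tau\min\big(1,(r\lambda_j)^{-4}\big).
\]
We sum over all $j$. By Parseval's identity and \eqref{Weyl}, we find $\int\|p_z\|_2^2\,dz\ll(r/\tau)r^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{classical}, part (1)}
If $\ell\le1$, Lemma \ref{geom}(2) gives $\|\mu_z\|_2\ll(\ell w)^{-1/2}$, which is enough. So let $\ell\ge1$. We shall widen the beam dyadically, cutting it where it comes close to $\Sigma$.

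Fix a smooth probability density $\omega$, supported in $[-2,2]$ and positive on $[-1,1]$, and write $\omega_r(t)=r^{-1}\omega(t/r)$. For $z\in Z$ put $d(t)=\dist(g_tz,\Sigma)$, the distance being taken from the base point. This function is $1$-Lipschitz. For $r=w,2w,4w,\dots$ choose $\zeta_r:\mathbb R\to[0,1]$ such that
\[
\zeta_r=0\ \text{ where }d\le100r,\qquad\zeta_r=1\ \text{ where }d\ge200r,\qquad\zeta_r^{(a)}\ll_ar^{-a}.
\]
Let $\nu[\zeta,r]$ be the density of the image of $\omega_\ell(t)\zeta(t)\omega_r(y)\,dt\,dy$ under the map which sends $(t,y)$ to the base point of $g_tz+(0,y)$.

Since $z$ is $(300\ell,300w)$-free, we have $\zeta_w=1$ on $[-2\ell,2\ell]$, and so $\mu_z\ll\nu[\zeta_w,w]$. Moreover $\zeta_r=0$ for $r>1/100$. Therefore
\begin{equation}\label{tele}
\mu_z\ll\sum_{r\le1/100}\Big(\nu[\zeta_r-\zeta_{2r},r]+\big(\nu[\zeta_{2r},r]-\nu[\zeta_{2r},2r]\big)\Big).
\end{equation}

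\textbf{Terms near the cone points.} The first term in \eqref{tele} only involves times with $100r\le d(t)\le400r$. By Lemma \ref{geom}(2), each time interval of length $r$ contributes $O(1/\ell)$ to its $L^2$ norm. Thus
\[
\|\nu[\zeta_r-\zeta_{2r},r]\|_2\ll\frac1{\ell r}\big|\{|t|\le3\ell:d(t)\le401r\}\big| .
\]
By the invariance of $dz$, the integral of this over $z$ is $O(r)$. The sum over $r$ is $O(1)$.

\textbf{Oscillating terms.} Fix $r$, let $\mathcal B=\{t:d(t)\le400r\}$ and define the $1$-Lipschitz function
\[
T(t)=\min\big(\ell,\max(100r,\dist(t,\mathcal B))\big).
\]
If $t\in\supp\zeta_{2r}$, then $d\ge100r$ on $[t-T(t),t+T(t)]$, so $g_tz$ is $(T(t),100r)$-free. Take a smooth partition of unity subordinate to boundedly overlapping intervals
\[
I_i=\{t:|t-t_i|\le T(t_i)/100\},
\]
with $a$-th derivatives $O_a(T(t_i)^{-a})$. The function $\ell\,\omega_\ell\zeta_{2r}$ obeys the same bounds on $I_i$, because $\zeta_{2r}$ only varies on $\mathcal B$, where $T=100r$.

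The function $\omega_r-\omega_{2r}$ has mean zero. Hence the part of the second term in \eqref{tele} which comes from $I_i$ equals $O(T(t_i)/\ell)$ times a $(\tau,4r)$-packet at $g_tz$. Here $t$ is any point of $I_i$, and $\tau$ is a power of two in $[T(t_i)/16,T(t_i)/8]$. Averaging over $t\in I_i$ and summing over $i$, we get
\[
\|\nu[\zeta_{2r},r]-\nu[\zeta_{2r},2r]\|_2\ll\frac1\ell\int_{-3\ell}^{3\ell}\sum_{\tau\asymp T(t)}m_{\tau,4r}(g_tz)\,dt,
\]
where $\tau\ge4r$ runs over powers of two.

We integrate over $z\in Z$. If $T(t)<\ell$, the trajectory of $g_tz$ comes within $400r$ of $\Sigma$ at a time of modulus at most $T(t)\ll\tau$. By Lemma \ref{geom}(1), this confines $g_tz$ to a set of measure $O(\tau r)$. By the Cauchy--Schwarz inequality and Lemma \ref{packet}, each pair $(\tau,r)$ then contributes
\[
\ll(\tau r)^{1/2}(\tau r)^{-1/2}=1,
\]
and there are $O(\log^2(1/w))$ pairs. If $T(t)=\ell$, we use instead that $g_tz\in g_tZ$. The contribution is $O((|Z|/(\ell r))^{1/2})$, and the sum over $r$ is geometric. \qed

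\subsection{Proof of Proposition \ref{classical}, part (2)}
The idea is that a beam which returns very often to one point must be almost periodic. Call a geodesic loop at $x$ a \emph{$(T,W)$-loop} if it has length at most $T$ and its initial vector is $(2T,W)$-free. For $W\le1\le T$,
\begin{equation}\label{loops}
\text{there are }O(T^2/W)\text{ such loops at each point }x.
\end{equation}
Indeed, the loops whose direction is within $W/(2T)$ of a given one end at distinct preimages of $x$ in its free rectangle. By Lemma \ref{geom}(2) there are $O(T)$ of these.

Let $A=w^{-1/17}$, so that $A^5\le\ell$. Let $\mathcal E_1$ be the set of vectors which fail to be $(20A,A^{-2})$-free or fail to be $(20A^5,A^{-6})$-free. Let $\mathcal E_2$ be the set of vectors which make an angle at most $Cw$ with a $(2A^5,A^{-6}/2)$-loop at their base point. By Lemma \ref{geom}(1) and \eqref{loops},
\begin{equation}\label{exc}
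|\mathcal E_1|\ll A^{-1},\qquad|\mathcal E_2|\ll wA^{16}=A^{-1}.
\end{equation}

Fix $z\in Z$ and $x\in M$. Choose a maximal family of preimages $(t_i,y_i)$ of $x$, for $1\le i\le q$, in the rectangle of $z$, subject to $t_{i+1}-t_i\ge2$. By Lemma \ref{geom}(2), we have $\mu_z(x)\ll q/(\ell w)$. The vectors $z_i=z+(t_i,y_i)$ are all based at $x$. We claim that
\begin{equation}\label{passes}
q\ll\frac\ell A+\int_{-2\ell}^{2\ell}1_{\mathcal E_1\cup\mathcal E_2}(g_tz)\,dt .
\end{equation}

If $g_{t_i}z$ fails to be $(10A,A^{-2})$-free or $(10A^5,A^{-6})$-free, then $g_tz\in\mathcal E_1$ for $|t-t_i|\le1$. Such indices are accounted for by the integral. We also discard $i=q$ and the $O(\ell/A)$ indices with $t_{i+1}-t_i>A$.

For every remaining $i$, the segment from $(t_i,y_i)$ to $(t_{i+1},y_{i+1})$ projects to a $(2A,A^{-2}/2)$-loop which makes an angle $O(w)$ with $z_i$. By \eqref{loops}, there are $O(A^4)$ such loops. Divide $[-\ell,\ell]$ into $O(\ell/A^5)$ intervals of length at most $A^5$. In each interval discard, for each loop, the last index attached to it. This removes $O(\ell/A)$ indices.

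For each surviving $i$ there is $k>i$ such that $t_k-t_i\le A^5$ and the angle between $z_i$ and $z_k$ is $O(w)$. For $|u|\le1$, the base points of $g_{t_i+u}z$ and $g_{t_k+u}z$ are then at distance $O(w)$. The rectangle of half-width $A^{-6}$ around $g_{t_i}z$ is free, and $wA^5=A^{-12}$ is much smaller than $A^{-6}$. So the trajectory between these two points can be closed up into a $(2A^5,A^{-6}/2)$-loop by changing its direction by $O(w)$. This means that $g_{t_i+u}z\in\mathcal E_2$ for $|u|\le1$, which proves \eqref{passes}.

The right hand side of \eqref{passes} does not depend on $x$. Integrating over $z$ and using \eqref{exc}, we obtain $\int_Z\|\mu_z\|_\infty dz\ll(Aw)^{-1}$. \qed

\subsection{Proof of Proposition \ref{classical}, part (3)}
On a translation surface the direction $\theta$ is globally defined, and every geodesic loop which avoids $\Sigma$ is a closed geodesic. The lengths of these are bounded below. By Masur's quadratic upper bound \cite{Ma}, there are $O(T^2)$ holonomy vectors $v$ of closed geodesics with $|v|\le T$. This remains true when multiples are included, as $\sum_k(T/k)^2\ll T^2$.

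Suppose that $4\ell w\|\mu_z\|_\infty\ge q\ge2$. Then some point has two preimages whose first coordinates differ by $O(\ell/q)$. They produce a holonomy vector with $|v|\ll\ell/q+w$ which makes an angle $O(w/|v|)$ with $\theta$. Since $w$ is small, this forces $|v|\ll\ell/q$ and $q\ll\ell$. Hence such vectors $z$ have measure
\[
\ll\sum_{|v|\ll\ell/q}\frac w{|v|}\ll\frac{\ell w}q .
\]
Summing over $q$ gives $\ell w\int_Z\|\mu_z\|_\infty dz\ll|Z|+\ell w\log(1/w)$. \qed

\section{Decomposing eigenfunctions into beams}

Throughout this section $\lambda$ is large, $\sum_j$ runs over the indices with $\lambda\le\lambda_j<2\lambda$, and
\[
L=\lfloor(\log\lambda)^2\rfloor,\qquad K=L^2 .
\]
We call a quantity \emph{negligible} if it is $O_A(\lambda^{-A})$ for every $A$, uniformly in $j$. For example, $\lambda^C2^{-L}$ is negligible. We omit negligible terms from our inequalities. The letter $n$ denotes a power of two with $1\le n\le n_*$, where $n_*$ is the largest power of two not exceeding $\lambda^{2/3}$. We put
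\[
\ell=\ell_n=n^2/\lambda,\qquad w=w_n=n/\lambda .
\]
Thus $w\le\ell\le1/w$ and $\lambda^{-1}\le w\le\lambda^{-1/3}$. Finally, $\Omega_n(A)$ is the set of $(A\ell_n,Aw_n)$-free vectors.

\subsection{Angular components}
Let $f=f_j$ and $\kappa=\lambda_j$. For $m\ge0$ define functions on $\mathcal X$ by
\[
a_{\pm m}=\Big(\frac{X\pm iY}{i\kappa}\Big)^mf .
\]
The eigenvalue equation and the definition of $X$ and $Y$ give, for all $m\in\mathbb Z$,
\begin{equation}\label{ladder}
(X\pm iY)a_m=i\kappa\,a_{m\pm1},\qquad a_m\circ R_\alpha=e^{-im\alpha}a_m .
\end{equation}
These functions are the Bessel coefficients of $f$. In polar coordinates on a disc which avoids $\Sigma$,
\begin{equation}\label{expansion}
f(D_z(\rho e^{i\vartheta}))=\sum_mi^ma_{-m}(z)J_m(\kappa\rho)e^{im\vartheta}.
\end{equation}

Let $\psi$ be an even function, supported in $(-1,1)$ and equal to one on $[-1/2,1/2]$, such that $|\psi^{(a)}|\le(CL)^a$ for $0\le a\le2L$. Such a function is obtained by convolving an indicator function with $O(L)$ uniform densities of width $\asymp1/L$. We define
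\[
\Phi_n=\Phi_{j,n}=\sum_m\psi(m/n)a_m,\qquad h_n(\alpha)=\sum_m\psi(m/n)e^{im\alpha}.
\]
One should think of $\Phi_n(x,\theta)$ as the part of $f$ at $x$ which travels within an angle $1/n$ of $\theta$. We have $\Phi_1=f$ and, by \eqref{ladder},
\begin{equation}\label{repro}
\Phi_{n/2}=\frac1{2\pi}\int_{-\pi}^{\pi}h_{n/2}(\alpha)\,\Phi_n\circ R_\alpha\,d\alpha\qquad(n\ge2).
\end{equation}

\begin{lem}\label{angular}
Suppose that $\dist(z,\Sigma)\ge Kw$. Then
\begin{equation}\label{mass}
\sum_j|\Phi_{j,n}(z)|^2\ll n\lambda^2 .
\end{equation}
Moreover, for $a+b\le L$,
\begin{equation}\label{derPhi}
|(X-i\kappa)^aY^b\Phi_n(z)|\le\lambda^C(CK/\ell)^a(CK/w)^b .
\end{equation}
\end{lem}

\begin{proof}
We use the standard estimate
\begin{equation}\label{Lommel}
\int_0^rJ_m(\kappa\rho)^2\rho\,d\rho\asymp r/\kappa\qquad\text{for }\kappa r\ge C(|m|+1),
\end{equation}
which follows from Lommel's integral and the uniform asymptotics of $J_m$, see \cite{Wa}.

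Let $r=Cw$. The disc of radius $r$ around the base point of $z$ is embedded, by Lemma \ref{geom}(3). By \eqref{expansion}, we have $\Phi_{j,n}(z)=\int f_jk_{\lambda_j}$, where $k_\kappa$ is supported on this disc and is given there by
\[
k_\kappa=\sum_m\psi(m/n)\,\frac{i^{-m}J_m(\kappa\rho)e^{-im\vartheta}}{2\pi\int_0^rJ_m(\kappa t)^2t\,dt}.
\]
From \eqref{Lommel} and $2J_m'=J_{m-1}-J_{m+1}$ we get, for $\lambda\le\kappa\le2\lambda$,
\[
\|k_\kappa\|_2^2+r^{-2}\|\partial_\kappa k_\kappa\|_2^2\ll n\lambda/r\ll\lambda^2 .
\]
We apply the Sobolev inequality in $\kappa$ on an interval of length $1/r$ containing $\lambda_j$, and then Bessel's inequality in $j$. This gives
\[
\sum_j|\Phi_{j,n}(z)|^2\ll\int_\lambda^{2\lambda}\big(r\|k_\kappa\|_2^2+r^{-1}\|\partial_\kappa k_\kappa\|_2^2\big)d\kappa\ll r\lambda^3\ll n\lambda^2 .
\]

Next, \eqref{expansion} and \eqref{Lommel} on the embedded disc of radius $C(n+L)/\lambda$ show that $a_m(z)\ll\lambda$ for $|m|\le n+L$. By \eqref{ladder}, the operator $X-i\kappa$ acts on the coefficients $\psi(m/n)$ as $i\kappa/2$ times a second difference, and $Y$ acts as $\kappa/2$ times a centred first difference. After $a$ operations of the first kind and $b$ of the second, the coefficients are supported on $|m|\le n+L$ and are at most $(C\lambda L^2/n^2)^a(C\lambda L/n)^b$. This proves \eqref{derPhi}.
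\end{proof}

\subsection{Setting aside the vertices}

\begin{prop}\label{decomp}
Up to a negligible error, $f_j$ is the sum of a function $f_j^{\Sigma}$ with
\begin{equation}\label{vertex}
\sum_j\|f_j^\Sigma\|_\infty^2\ll K^C\lambda^2
\end{equation}
and of $O(\log\lambda)$ pieces of the form
\[
F_j(x)=\int G_j(x,\theta)\,d\theta,\qquad G_j=\beta\,\Phi_{j,n}.
\]
For each piece, the scale $n$ and the function $\beta$ are independent of $j$. We have $|\beta|\ll K$, and $\beta$ vanishes outside a set $Z\subset\Omega_n(K)$ with $|Z|\ll K^{10}\ell w$. Moreover,
\begin{equation}\label{derG}
|(X-i\lambda_j)^aY^bG_j|\le\lambda^C(K^2/\ell)^a(K^2/w)^b\qquad(a+b\le L).
\end{equation}
\end{prop}

\begin{proof}
Let $\gamma$ be a probability density on $(-\ell,\ell)\times(-w,w)$ with $\|\partial_s^a\partial_y^b\gamma\|_1\le(CL/\ell)^a(CL/w)^b$ for $a+b\le L$. Put
\[
\chi_n(z)=\int1_{\Omega_n(K^3)}(z+v)\gamma(v)\,dv\qquad\text{for }z\in\Omega_n(2),
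\]
and $\chi_n=0$ elsewhere. Then $\chi_n$ equals one on $\Omega_n(K^3+1)$, vanishes outside $\Omega_n(K^3-1)$, and satisfies $|X^aY^b\chi_n|\le(CL/\ell)^a(CL/w)^b$ for $a+b\le L$. With $U_n=\int\chi_n\Phi_n\,d\theta$, we write
\[
f=(f-U_1)+\sum_{2\le n\le n_*}(U_{n/2}-U_n)+U_{n_*}.
\]

We take $f^\Sigma=f-U_1=f\int(1-\chi_1)\,d\theta$. It is supported within distance $O(K^3/\lambda)$ of $\Sigma$. Applying \eqref{Moser} to $|f_j|$, and then \eqref{Weyl}, we obtain
\[
\sum_j\|f_j^\Sigma\|_\infty^2\ll\lambda^2\int_{\dist(x,\Sigma)\ll K^3/\lambda}\sum_jf_j^2\,dx\ll K^6\lambda^2 .
\]

The term $U_{n_*}$ has the required form with $\beta=\chi_{n_*}$ and $Z=\Omega_{n_*}(K)$, because $\ell w\asymp1$ at this scale.

For the other terms we use \eqref{repro}. Summation by parts, $L$ times, shows that $h_{n/2}(\alpha)$ is negligible for $K/n\le|\alpha|\le\pi$. As $h_{n/2}$ has mean one, $U_{n/2}-U_n$ differs negligibly from $\int\beta\Phi_n\,d\theta$, where
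\[
\beta=\frac1{2\pi}\int_{|\alpha|\le\min(\pi,K/n)}h_{n/2}(\alpha)\big(\chi_{n/2}\circ R_{-\alpha}-\chi_n\big)d\alpha .
\]
Since $|h_{n/2}|\ll n$, we have $|\beta|\ll K$. Since $\ell/n=w$, we have
\[
R_\alpha\Omega_n(A)\subset\Omega_n\big(A/(2K)\big)\qquad\text{for }|\alpha|\le K/n .
\]
It follows that $\beta$ vanishes outside $Z=\Omega_n(K)\setminus\Omega_n(K^5)$. This set has measure $O(K^{10}\ell w)$ by Lemma \ref{geom}(1).

On a rotated function, $X$ acts as $\cos\alpha\,X\pm\sin\alpha\,Y$. So each derivative of $\beta$ along $X$ costs at most $CL/\ell+(K/n)CL/w\le CLK/\ell$. Each derivative along $Y$ costs at most $CL/w$. Together with \eqref{derPhi}, this gives \eqref{derG}.
\end{proof}

For the rest of this section we fix one piece from Proposition \ref{decomp}. For a measurable set $Z'\subset\mathcal X$ we define the square function
\[
S_j^{Z'}(x)=\int1_{Z'}|G_j|^2\,d\theta,\qquad S_j=S_j^{\mathcal X}.
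\]
We shall only use $Z'=\mathcal X$ and, on a translation surface, $Z'=\{\theta\in I\}$ for an arc $I$. In both cases $Z'$ is invariant under the maps $z\mapsto z+v$.

\begin{lem}\label{master}
For such $Z'$ and $1\le q\le\infty$,
\[
\sum_j\|S_j^{Z'}\|_q\ll K^Cn\lambda^2\int_{Z\cap Z'}\|\mu_z\|_q\,dz .
\]
\end{lem}

\begin{proof}
Let $z\in Z$. By \eqref{derG}, on the rectangle $|s|\le\ell/K^3$, $|y|\le w/K^3$, the function $e^{-i\lambda_js}G_j(z+(s,y))$ differs negligibly from its Taylor polynomial of degree $L-1$. The maximum of such a polynomial on a rectangle is at most $L^2$ times its root mean square, as one sees by expanding in Legendre polynomials. Hence
\[
|G_j(z)|^2\ll\frac{K^C}{\ell w}\int_{|s|\le\ell,\ |y|\le w}|G_j(z+v)|^2\,dv .
\]
We integrate this over $Z\cap Z'$ against a non-negative function of the base point, and we change variables from $z$ to $z+v$. It follows that, almost everywhere,
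\[
S_j^{Z'}(x)\ll K^C\int_{Z\cap Z'}|G_j(z)|^2\mu_z(x)\,dz .
\]
The lemma follows from Minkowski's inequality and \eqref{mass}.
\end{proof}

\subsection{Correlations of length four}

\begin{lem}\label{square}
We have $\|F_j\|_4^2\ll K^3n^{-1}\|S_j\|_2$.
\end{lem}

\begin{proof}
We drop the index $j$ and put $\delta=K^3/n$. As $|F|^2\le S$, we may assume that $\delta$ is small. We have
\[
\int_M|F|^4=\frac1{(2\pi)^3}\iiint\int_{\mathcal X}H\,dz\,d\alpha_2\,d\alpha_3\,d\alpha_4,\qquad
H=G\cdot(G\circ R_{\alpha_2})\,(\overline G\circ R_{\alpha_3})\,(\overline G\circ R_{\alpha_4}).
\]
Let $u_1=1$, $u_2=e^{i\alpha_2}$, $u_3=-e^{i\alpha_3}$ and $u_4=-e^{i\alpha_4}$. Put $\sigma=\sum u_i$ and $\rho=\max|\operatorname{Im}u_i|$. Writing $X$ and $Y$ in the rotated frames and using \eqref{derG}, we find
\begin{align*}
|(X-i\kappa\operatorname{Re}\sigma)^LH|&\le\lambda^C\big(CK^2(\ell^{-1}+\rho w^{-1})\big)^L,\\
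|(Y-i\kappa\operatorname{Im}\sigma)^LH|&\le\lambda^C\big(CK^2w^{-1}\big)^L .
\end{align*}
Since $H$ vanishes near $\Sigma$, its derivatives along $X$ and $Y$ have integral zero. Recall that $\lambda\ell=n^2$ and $\lambda w=n$. We conclude that $\int H\,dz$ is negligible unless
\begin{equation}\label{resonance}
|\operatorname{Re}\sigma|\le\delta(\delta+\rho),\qquad|\operatorname{Im}\sigma|\le\delta .
\end{equation}

We show that \eqref{resonance} forces the $u_i$ to cancel in pairs, up to $O(\delta)$. We use the identity
\[
(1+u_2)(1+u_3)(1+u_4)=\sigma+u_2u_3u_4\,\overline\sigma .
\]
If $\rho\le1/10$, then two of the four $u_i$ are close to $1$ and two are close to $-1$, since $\sigma$ is small. Thus $u_2u_3u_4=1+O(\rho)$, and this holds trivially if $\rho>1/10$. Let $d\le d'\le d''$ be the numbers $|1+u_i|$ for $i=2,3,4$. The identity and \eqref{resonance} give
\[
dd'd''\ll\delta(\delta+\rho).
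\]
As $\sum_{i\ge2}(1+u_i)=2+\sigma$, we have $d''\ge1/2$. Two of the $u_i$ lie within $d'$ of $-1$, so the last one is $1+O(d'+\delta)$, and therefore $\rho\ll d'+\delta$. It follows that $dd'\ll\delta(\delta+d')$, which implies $d\ll\delta$. So $u_1$ cancels with one of the other three up to $O(\delta)$. The remaining two cancel up to $O(\delta)$ as well, because $\sigma\ll\delta$.

At each $x$, the Cauchy--Schwarz inequality bounds the integral of $|H|$ over these configurations of four directions by $O((\delta S(x))^2)$. This proves the lemma.
\end{proof}

\subsection{The sixth moment on translation surfaces}
Suppose that $M$ is a translation surface. For an arc $I$ we write $F_j^I=\int_IG_j\,d\theta$ and $S_j^I=\int_I|G_j|^2d\theta$.

We recall the decoupling theorem \cite[Theorem 1.1]{BD}. Divide a compact $C^3$ plane curve of curvature $\asymp1$ into arcs $J$ of length $\asymp1/B$. If $u_J$ has Fourier support within $O(B^{-2})$ of $J$, then
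\begin{equation}\label{decoupling}
\Big\|\sum_Ju_J\Big\|_{L^6(\mathbb R^2)}^2\ll_\epsilon B^\epsilon\sum_J\|u_J\|_{L^6(\mathbb R^2)}^2 ,
\end{equation}
uniformly for graphs which are bounded in $C^3$.

\begin{lem}\label{six}
Let $\epsilon>0$. There is a partition of the circle into arcs $I$, independent of $j$, such that
\[
\|F_j\|_6^2\ll\lambda^{5\epsilon}n^{-1}\sum_I\|S_j^I\|_3 .
\]
\end{lem}

\begin{proof}
Let $B=\lfloor\lambda^\epsilon\rfloor$. Let $I$ be an arc with centre $\theta_I$ and length $\rho$, where $B^4/n\le\rho\le1/10$. Divide it into $B$ equal arcs $J$. We claim that
\begin{equation}\label{step}
\|F^I\|_6^2\ll B^\epsilon\sum_J\|F^J\|_6^2 .
\end{equation}

We use coordinates $v=(s,y)$ adapted to $\theta_I$. Let $\varphi$ be a fixed smooth bump function, rescaled so as to be supported in
\[
\mathcal T=\Big\{|s|\le\frac{B^3}{\lambda\rho^2},\ |y|\le\frac{B^3}{\lambda\rho}\Big\}.
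\]
Let $V$ be the set of $x$ such that the rectangle $2\mathcal T$ is free at $(x,\theta_I)$. Since $\rho\ge B^4/n$, any rotation of $10\mathcal T$ by an angle at most $\rho$ lies in $(-\ell,\ell)\times(-w,w)$. So if $G(x',\theta)\ne0$ for some $\theta\in I$, then $x'+\mathcal T\subset V$. Consequently, for $u=F^I$ and for $u=F^J$,
\begin{equation}\label{fubini}
\int_V\|\varphi\cdot u(x+\cdot)\|_{L^6(\mathbb R^2)}^6\,dx=\|\varphi\|_6^6\,\|u\|_{L^6(M)}^6 .
\end{equation}

Let $x\in V$ and $\theta=\theta_I+\alpha\in I$. By \eqref{derG}, each application of $\partial_s-i\kappa\cos\alpha$ to $\varphi\cdot G(x+\cdot,\theta)$ costs $O(\lambda\rho^2B^{-3})$. Each application of $\partial_y-i\kappa\sin\alpha$ costs $O(\lambda\rho B^{-3})$. Up to a negligible error, this function therefore has Fourier support in the box with centre $\kappa(\cos\alpha,\sin\alpha)$ and sides $\lambda\rho^2B^{-2}$ and $\lambda\rho B^{-2}$.

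The affine map $(\xi_1,\xi_2)\mapsto((\xi_1-\kappa)/(\kappa\rho^2),\xi_2/(\kappa\rho))$ sends these boxes into the $O(B^{-2})$-neighbourhood of a curve of curvature $\asymp1$. Hence \eqref{decoupling} applies to the functions $\varphi\cdot F^J(x+\cdot)$. We take the $L^3(V)$ norm in $x$, and use the triangle inequality and \eqref{fubini}. This gives \eqref{step}.

Starting from $100$ equal arcs, we apply \eqref{step} $O(1/\epsilon)$ times, until the arcs have length less than $B^4/n$. The total loss is $O(\lambda^\epsilon)$. On the final arcs, the Cauchy--Schwarz inequality gives $|F^I|^2\le B^4n^{-1}S^I$.
\end{proof}

\section{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Dirichlet and Neumann eigenfunctions of $P$ extend, by odd and even reflection respectively, to eigenfunctions of the double $M$. After normalisation they form part of an orthonormal eigenbasis. By Weyl's law and a dyadic decomposition, it is enough to prove that, for large $\lambda$,
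\begin{equation}\label{goal}
\sum_j\|f_j\|_4^2\ll K^C\lambda^2,\qquad\sum_j\|f_j\|_\infty^2\ll K^C\lambda^{3-1/51},
\end{equation}
where the sums run over $\lambda\le\lambda_j<2\lambda$. By Proposition \ref{decomp}, it suffices to prove \eqref{goal} for one piece $F_j$.

We combine Lemma \ref{square}, Lemma \ref{master} and Proposition \ref{classical}(1). Since $|Z|\ll K^{10}\ell w$, we get
\[
\sum_j\|F_j\|_4^2\ll K^C\lambda^2\int_Z\|\mu_z\|_2\,dz\ll K^C\lambda^2 .
\]

For the second bound, we use $|F_j|^2\le S_j$ and Lemma \ref{master}:
\begin{equation}\label{sup}
\sum_j\|F_j\|_\infty^2\ll K^Cn\lambda^2\int_Z\|\mu_z\|_\infty\,dz .
\end{equation}
If $\ell\ge w^{-1/2}$, the integral is $O(w^{-16/17})$ by Proposition \ref{classical}(2). Otherwise Lemma \ref{geom}(2) gives $\|\mu_z\|_\infty\ll(1+\ell)/(\ell w)$, and the integral is $O(K^{10}w^{-1/2})$. In both cases, as $n=\lambda w$ and $w\le\lambda^{-1/3}$, the right hand side of \eqref{sup} is
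\[
\ll K^C\lambda^3w^{1/17}\le K^C\lambda^{3-1/51}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
The double of a rational polygon has finite rotational holonomy. So it has a finite cover, branched over $\Sigma$, which is a translation surface. Orthogonal eigenfunctions lift to orthogonal eigenfunctions, and we may assume that $M$ is a translation surface. Proposition \ref{classical}(3) then gives
\[
\int_Z\|\mu_z\|_3\,dz\ll\int_Z\|\mu_z\|_\infty\,dz\ll K^C .
\]
We apply Lemma \ref{six}, and then Lemma \ref{master} to each arc. The sets $Z\cap\{\theta\in I\}$ are disjoint, so $\sum_j\|F_j\|_6^2\ll K^C\lambda^{2+5\epsilon}$. Since $n\le\lambda^{2/3}$, the bound \eqref{sup} gives $\sum_j\|F_j\|_\infty^2\ll K^C\lambda^{2+2/3}$. The theorem follows as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The upper bounds on the norms follow from Theorems \ref{main} and \ref{rational}, by Markov's inequality on dyadic blocks of indices. For the $L^6$ norm we let $\epsilon$ tend to zero sufficiently slowly. H\"older's inequality gives
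\[
\|f_j\|_1\ge\|f_j\|_4^{-2},\qquad\int_Af_j^2\le|A|^{1/2}\|f_j\|_4^2,
\]
which proves (1) and (2).

Finally, let $\mathcal D$ be a nodal domain. The even extension of $|f_j|1_{\mathcal D}$ to $M$ is a weak subsolution of $\Delta+\lambda_j^2$. So \eqref{Moser} gives $\sup_{\mathcal D}|f_j|^4\ll\lambda_j^2\int_{\mathcal D}f_j^4$. Summing over $\mathcal D$ proves (3).
\end{proof}

\end{document}
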